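\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof.} }
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}

\title[Maximal Functions along Convex Curves]{Maximal Functions along Convex Curves by\\
Single-Pass Alternating Thresholding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A convex plane curve $(t,\gamma(t))$ may contain arbitrarily flat arcs, so that averages along it
cannot be treated by curvature methods. Nagel, Vance, Wainger, and Weinberg proved in 1985 that the
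associated maximal function is nevertheless bounded on $L^p$, $p\ge2$, whenever
$h(t)=t\gamma'(t)-\gamma(t)$ is doubling. Exponents below $2$ have required additional hypotheses.

In this paper we determine the exact range of exponents under doubling alone. The maximal function
of every doubling convex curve is bounded on $L^p$ for all $p>3/2$, and for one smooth doubling
curve it is not even of weak type $(3/2,3/2)$. The critical exponent is that of the
Szemer\'edi--Trotter theorem. The proof thresholds once in a system of {\em tubes} and once in a
system of {\em patches}, and controls what remains by a {\em cluster coherence}.
\end{abstract}

\keywords{Maximal Function. Convex Curves. Doubling. Thresholding. Cluster Coherence. Incidences}

\maketitle

\section{Introduction}

A function on the plane can be recovered almost everywhere from its averages over small discs.
Whether discs may be replaced by short arcs of a fixed curve depends on the $L^p$ behavior of a
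maximal function. For curves which are curved to finite order, this function is bounded for every
$p>1$; see the survey by Stein and Wainger \cite{SW78}, and \cite{STW04,HH26} for the behavior near
and below $p=1$. For curves which are merely convex, a substitute for curvature is needed.

Such a substitute was found by Nagel, Vance, Wainger, and Weinberg. It is a doubling condition on
the intercept $h$ of the tangent line. This condition characterizes the $L^2$ boundedness of the
Hilbert transform along the odd extension of the curve \cite{NVWW83}, and it implies that the maximal
function is bounded on $L^p$ for $p\ge2$ \cite{NVWW85}. The full range $p>1$ was later obtained under
stronger assumptions: doubling of $\gamma'$ \cite{CCC86}, the inequality $h'(t)\ge c\,h(t)/t$
\cite{CCVWW89}, and the more general conditions of \cite{CZ94,Zie94}. Doubling of $h$ alone does
not yield a complete $L^p$ theory; see the examples in \cite{CCVWW89,Chr91}. To the best of our
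knowledge, it was not known to imply a maximal inequality for any $p<2$.

\medskip

In this paper we close this gap, by an argument with a parallel in image separation. Kutyniok \cite{Kut14} separates
points from curves by a single pass of thresholding through two complementary systems, one pointlike
and one curvelike. The error is then controlled by the cluster coherence of Donoho and Kutyniok
\cite{DK13}, which measures interactions only on the cluster selected by the thresholds. We apply
a similar scheme, with the two steps in reverse order, to the adjoint of the maximal operator. The
classical $L^2$ argument counts all pairs of crossing arcs. After thresholding, only the pairs in one
small cluster need to be counted, and this improves the dual exponent from $2$ to $3$.

\subsection{A Maximal Function Problem}

Let $\gamma:[0,\infty)\to\bR$ be continuous and convex with $\gamma(0)=0$, let $\gamma'$ be its
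right derivative, and set
\[
\Gamma(t)=(t,\gamma(t)),\qquad h(t)=t\gamma'(t)-\gamma(t).
\]
The function $h$ is nonnegative and nondecreasing. For a Borel function $f$ on $\bR^2$, the maximal
function along $\Gamma$ is
\[
M_\gamma f(x)=\sup_{r>0}\frac1r\int_0^r|f(x-\Gamma(t))|\,dt .
\]

\begin{definition}
The curve is {\em doubling} if there is an integer $d\ge1$ such that
\begin{equation}\label{eq:doubling}
h(2^dt)\ge2h(t)\qquad\text{for all }t>0 .
\end{equation}
The {\em Doubling Problem} asks for which $p$ the operator $M_\gamma$ is bounded on $L^p(\bR^2)$ for
every doubling curve.
\end{definition}

\subsection{Two Geometric Systems}

We will approximate $\Gamma$ by polygons and retain one side at each scale. The resulting families
of segments have the following structure. Throughout, $\eps=1/100$ and
$\Pi(v,w)=\{\alpha v+\beta w:|\alpha|,|\beta|\le1\}$.

\begin{definition}
Let $p_k,v_k,w_k\in\bR^2$, $1\le k\le K$, with $v_k,w_k$ linearly independent, and let
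$P_k=\Pi(v_k,w_k)$. These vectors form a {\em separated system} if
\begin{align}
p_k+P_k&\subseteq\eps P_a&&\text{for }k<a,\label{eq:S1}\\
P_k&\subseteq\eps\,\Pi(v_a,v_b)&&\text{for }k<a<b.\label{eq:S2}
\end{align}
We write $\sigma_k$ for the uniform probability measure on the segment $p_k+[-1,1]v_k$.
\end{definition}

By symmetry and convexity, \eqref{eq:S1} also gives $-p_k+P_k\subseteq\eps P_a$ and
$P_k\subseteq\eps P_a$. Define coordinates by $x=\alpha_k(x)v_k+\beta_k(x)w_k$. We use two
families of sets.
\begin{itemize}
\item {\it Tubes}, which are curvelike. A $k$-tube is a set
$T=\{i\le\alpha_k<i+1,\ \beta_k\in I\}$, where $i\in\bZ$ and $I$ is a half-open dyadic interval with
$|I|\le1$. It is a {\em cell} if $|I|=1$.
\item {\it Patches}, which are pointlike. These are the sets $x+P_j$, which form nested
neighborhoods of the point $x$.
\end{itemize}
To a $k$-tube $T$ we attach a strip, a linear functional, and an open enlargement,
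\[
S_T=\{\beta_k\in I\},\qquad \nu_T=\beta_k/|I|,
\]
\[
T^*=\{i-1<\alpha_k<i+2,\ \operatorname{dist}(\beta_k,I)<2|I|\}.
\]
Then $|T^*|=15|T|$, and for $x\in T$,
\begin{equation}\label{eq:star}
|\alpha_k(y-x)|<1\ \text{ and }\ |\nu_T(y-x)|<2\quad\Longrightarrow\quad y\in T^* .
\end{equation}

\subsection{Boundedness via Thresholding}\label{subsec:thresholding}

Fix a separated system, shifts $z_k\in-p_k+P_k$, and pairwise disjoint Borel sets $F_k$ whose
union $F$ has finite measure. Let $e_k(x)$ be the mean of $1_{F_k+z_k}$ over the segment through $x$
which is parallel to $v_k$ and spans the $k$-cell of $x$. Thus $0\le e_k\le1$, on each cell $e_k$
depends only on $\beta_k$, and
\begin{equation}\label{eq:mass}
\int_Te_k=|T\cap(F_k+z_k)|\qquad\text{for every $k$-tube }T .
\end{equation}
The sum $\sum_ke_k$ is a discretized adjoint of the maximal operator. To estimate the set on which
it exceeds a level $r$, we run the procedure in Figure \ref{fig:algorithm}.

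\begin{figure}[ht]
\centering
\framebox{\begin{minipage}{4.7in}
\medskip
{\sc \underline{Tube-Patch-Thresholding}}
\medskip

{\bf Parameters:} Level $r\ge100$, exponent $\delta\in(0,1)$, and $\lambda=r^{\delta-1}$.
\medskip

{\bf Algorithm:}
\begin{itemize}
\item[1)] {\it Threshold Tubes:}
\begin{itemize}
\item[a)] Call a $k$-cell heavy if the mean of $e_k$ on it exceeds $\lambda$.
\item[b)] Inside the other $k$-cells, let $\cT_k$ be the family of maximal $k$-tubes on which the
mean of $e_k$ exceeds $\lambda$.
\end{itemize}
\item[2)] {\it Reconstruct and Residualize:}
\begin{itemize}
\item[a)] Set $\Omega_k=\bigcup_{T\in\cT_k}T^*$ and $N=\sum_k1_{\Omega_k}$.
\item[b)] Split $e_k=e_k^{\rm heavy}+e_k^{\rm tube}+e_k^{\rm res}$ by restricting $e_k$ to the heavy
cells, to the tubes in $\cT_k$, and to the rest of the plane.
\end{itemize}
\item[3)] {\it Threshold Patches:}
\begin{itemize}
\item[a)] Set $W=\{N>r/100\}$.
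\item[b)] Let $\kappa(x)$ be the largest $j$ with $x+P_j\subseteq W$, and let $\kappa(x)=0$ if there
is none.
\end{itemize}
\end{itemize}
\medskip

{\bf Output:} Significant tubes $\cT_k$, significant set $W$, cut-off index $\kappa$.
\medskip
\end{minipage}}
\caption{One pass of thresholding for $\sum_ke_k$ at level $r$.}
\label{fig:algorithm}
\end{figure}

The analysis of this procedure leads to our main result, which is proved in Section \ref{sec:bounded}.
No smoothness of $\gamma$ is assumed.

\begin{theorem}{\sc Boundedness along Doubling Curves.}\label{theo:main}
If $\gamma$ satisfies \eqref{eq:doubling} and $p>3/2$, then
\[
\|M_\gamma f\|_p\le C\|f\|_p ,
\]
where $C$ depends only on $p$ and $d$.
\end{theorem}

\subsection{Sharpness}

The range in Theorem \ref{theo:main} cannot be enlarged, not even for smooth curves and small radii.
The following two results are proved in Section \ref{sec:sharp}.

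\begin{theorem}{\sc Failure at the Critical Exponent.}\label{theo:sharp}
There is a convex $\gamma\in C^\infty[0,\infty)$ satisfying \eqref{eq:doubling} with $d=1$ for which
$M_\gamma$ is not of weak type $(p,p)$ for any $1\le p\le3/2$. This remains true if the supremum is
restricted to $r=2^{-j}$, $j\ge0$.
\end{theorem}

Hence the answer to the Doubling Problem is exactly $p>3/2$. We claim no priority for the mere
existence of doubling curves with $M_\gamma$ unbounded for some $p>1$; the role of Theorem
\ref{theo:sharp} is to match Theorem \ref{theo:main}, endpoint included.

\begin{corollary}{\sc Differentiation.}\label{coro:diff}
Let $1\le p\le\infty$. The relation
\[
\lim_{r\to0}\frac1r\int_0^rf(x-\Gamma(t))\,dt=f(x)\qquad\text{for almost every }x
\]
holds for all doubling curves and all $f\in L^p_{\rm loc}(\bR^2)$ if and only if $p>3/2$.
\end{corollary}

\subsection{Extensions}

\begin{itemize}
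\item {\it Arbitrary Directions.} Our abstract estimate, Theorem \ref{theo:segments}, holds for every
separated system. The directions of the segments need not be ordered, lacunary, or evenly spaced.
\item {\it Hilbert Transforms.} For the odd convex curves considered in \cite{NVWW83}, Theorem
\ref{theo:main} shows that $L^2$ boundedness of the Hilbert transform forces $L^p$ boundedness of the
maximal function for all $p>3/2$.
\item {\it What Is Not Decided.} We do not know whether restricted weak type $(3/2,3/2)$ holds. We
also do not treat curves which fail \eqref{eq:doubling}, or the related problem of Seeger and Wright
\cite{SW11} on lacunary dilates of a fixed convex curve.
\end{itemize}

\section{Incidence Viewpoint}

\subsection{Road Map to the Two Thresholds}

The following heuristic explains the choices in Figure \ref{fig:algorithm}; it is not used in the
proofs. Imagine that each $e_k$ is the indicator function of a union of long thin strips in direction
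$v_k$, and that $\sum_ke_k$ has mean $1$. Strips in two different directions behave like independent
events. Hence the points lying on $r$ strips have density $O(r^{-2})$. This is the $L^2$ theory.

Now widen each strip by the factor $1/\lambda$. The number $N$ of widened strips through a point has
mean about $1/\lambda$ and variance $O(1/\lambda)$. If $1/\lambda$ is slightly smaller than $r$, then
$W=\{N>r/100\}$ lies far above the mean and has density about $r^{-1}$. A point on $r$ thin strips
belongs to $W$, and thin crossings fill only a fraction $\lambda^2\approx r^{-2}$ of the wide ones. The
bound improves to $r^{-3}$, as in the Szemer\'edi--Trotter theorem \cite{ST83}.

\subsection{Relation to Earlier Arguments}

Widening tubes before applying an $L^2$ estimate is the mechanism behind the incidence bounds of Guth,
Solomon, and Wang \cite{GSW19}. Their tubes have a common width and are well spaced, and their bounds
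lose a small power of the width. Here the widths and directions are arbitrary, and no loss in their
number is affordable. The comparison of three tubes in Lemma \ref{lemm:long} replaces the spacing
hypothesis. We use no theorem from \cite{Kut14,GSW19,ST83}.

The remaining tools are classical. Step 1) is a Calder\'on--Zygmund stopping rule, the dual formulation
follows C\'ordoba and Fefferman \cite{CF75}, and counting pairs of tubes follows C\'ordoba \cite{Cor77}.
The parallelograms $P_k$ are versions of the balls in \cite{CCVWW89}, and Lemma \ref{lemm:elongated}
is a variant of the Fourier argument in \cite{NVWW85}.

\section{Geometry of the Thresholded Tubes}\label{sec:tubes}

In this section and the next we work in the setting of Section \ref{subsec:thresholding}. Constants
$C$ may depend on $\delta$, but not on $r$, the system, the shifts, or the sets $F_k$.

\subsection{Estimates for Coarse and Fine Parts}

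For $A\ge1$, define the coarse averages
\[
u_{k,A}(x)=\frac{|(F_k+z_k)\cap(x+AP_k)|}{|P_k|},\qquad U_A=\sum_ku_{k,A}.
\]
The proofs of the next two lemmata are given in Section \ref{subsec:proofs1}.

\begin{lemma}\label{lemm:coarse}
For each $A\ge1$ and $m=1,2,\dots$, we have $\int U_A^m\le C_{A,m}|F|$.
\end{lemma}

Let $\rho_k$ be the uniform probability measure on $[-1,1]v_k$, and let $\chi_k=|P_k|^{-1}1_{P_k}$.
We call $u\ge0$ {\em $k$-elongated} if $u\le2\rho_k*u$. Each of $e_k$, $e_k^{\rm res}$, and
$1_{\Omega_k}$ is $k$-elongated, since wherever it is nonzero it is constant on a translate of
$[0,1)v_k$ containing the point.

\begin{lemma}\label{lemm:elongated}
If $u_k\in L^2$ is $k$-elongated for each $k$, then
\[
\sum_ku_k\le2\sum_k\chi_k*u_k+E,\qquad\text{where }\ \|E\|_2^2\le C\sum_k\|u_k\|_2^2 .
\]
\end{lemma}

Every $k$-cell meeting $x+P_k$ lies in $x+2P_k$. Hence \eqref{eq:mass} gives
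\begin{equation}\label{eq:chi}
\chi_k*e_k\le u_{k,2}.
\end{equation}
Since $\|e_k\|_2^2\le|F_k|$, the two lemmata yield the basic $L^2$ estimate
\begin{equation}\label{eq:L2}
\Big\|\sum_ke_k\Big\|_2^2\le C|F| .
\end{equation}

\subsection{The Discarded Components}

The tubes in $\cT_k$ are disjoint, and none of them is a cell. By maximality,
\begin{equation}\label{eq:CZ}
\lambda|T|<\int_Te_k\le2\lambda|T|\qquad\text{for }T\in\cT_k .
\end{equation}
Lebesgue's differentiation theorem in the variable $\beta_k$ gives $e_k^{\rm res}\le\lambda$ almost
everywhere.

\begin{lemma}\label{lemm:discard}
\[
\Big|\Big\{\sum_ke_k^{\rm heavy}>\frac r4\Big\}\Big|+\Big|\Big\{\sum_ke_k^{\rm res}>\frac r4\Big\}\Big|
\le C\lambda r^{-2}|F| .
\]
\end{lemma}

\pf The $k$-cell of $x$ lies in $x+P_k$ and has area $|P_k|/4$. If it is heavy, then
$u_{k,1}(x)>\lambda/4$. Thus $\sum_ke_k^{\rm heavy}\le4U_1/\lambda$, and the first set lies in
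$\{U_1>r^\delta/16\}$. By Lemma \ref{lemm:coarse} with $\delta m\ge3$, its measure is at most
$Cr^{-3}|F|\le C\lambda r^{-2}|F|$.

Next, $\|e_k^{\rm res}\|_2^2\le\lambda|F_k|$. Lemma \ref{lemm:elongated} and \eqref{eq:chi} give
$\sum_ke_k^{\rm res}\le2U_2+E$ with $\|E\|_2^2\le C\lambda|F|$. Chebyshev's inequality, applied to
$U_2^3$ and to $E^2$, bounds the second set. \qed

\subsection{Size of the Significant Set}

\begin{proposition}\label{prop:W}
The set $W$ is open, and
\[
\int_WN^2\le C\lambda^{-1}|F|,\qquad |W|\le Cr^{-1}|F| .
\]
\end{proposition}

\pf Each $\Omega_k$ is open, hence so is $W$. By \eqref{eq:CZ}, $\lambda|T^*|\le15\int_Te_k$ for
$T\in\cT_k$, so that $|\Omega_k|\le15|F_k|/\lambda$. If $T^*$ meets $x+P_k$, then $T\subseteq x+3P_k$.
Together with \eqref{eq:mass}, this gives $\lambda\,\chi_k*1_{\Omega_k}\le15u_{k,3}$. We apply Lemma
\ref{lemm:elongated} to the functions $\lambda1_{\Omega_k}$ and obtain
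\[
\lambda N\le30U_3+E,\qquad\|E\|_2^2\le C\lambda|F| .
\]
On $W$ we have $\lambda N>r^\delta/100$. So at each point of $W$, either $\lambda N\le2E$, or else
$\lambda N\le60U_3$ and $U_3>r^\delta/6000$. Choosing $m$ with $\delta(m-2)\ge1$,
\[
\lambda^2\int_WN^2\le4\|E\|_2^2+Cr^{-\delta(m-2)}\int U_3^m\le C\lambda|F| .
\]
Finally, $|W|\le(100/r)^2\int_WN^2$ and $\lambda^{-1}\le r$. \qed

\section{Geometry of the Thresholded Patches}\label{sec:patches}

It remains to study $\sum_ke_k^{\rm tube}$. At a point $x$, we call the indices $k\le\kappa(x)+1$
{\em short} and the others {\em long}.

\subsection{Short Indices}

\begin{lemma}\label{lemm:short}
The set $X=\{x:\sum_{k\le\kappa(x)+1}e_k(x)>r/4\}$ satisfies $|X|\le Cr^{-3}|F|$.
\end{lemma}

\pf For $x\in X$ we have $\sum_{k<\kappa(x)}e_k(x)>r/4-2>r/8$. In particular, $\kappa(x)\ge1$.
Going through the values of $\kappa$ in decreasing order, choose a maximal disjoint subfamily
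$x_i+P_{j_i}$ of the patches $x+P_{\kappa(x)}$, $x\in X$. These patches lie in $W$. Each $x\in X$
belongs to some $x_i+2P_{j_i}$ with $j_i\ge\kappa(x)$, and then $\sum_{k<j_i}e_k(x)>r/8$.

The value $e_k(x)$ depends only on $F_k\cap(x-z_k+P_k)$. By \eqref{eq:S1}, on $x_i+2P_{j_i}$ the
functions $e_k$ with $k<j_i$ do not change if $F_k$ is replaced by $F_k\cap(x_i+3P_{j_i})$. Applying
\eqref{eq:L2} to these smaller sets,
\[
\Big|\Big\{x\in x_i+2P_{j_i}:\sum_{k<j_i}e_k(x)>\frac r8\Big\}\Big|\le Cr^{-2}|P_{j_i}| .
\]
Summing over $i$ gives $|X|\le Cr^{-2}|W|$, and Proposition \ref{prop:W} finishes the proof. \qed

\subsection{Cluster Coherence}

We use a summed version of cluster coherence, in which the cluster is determined by $W$.

\begin{definition}
A pair $(T,T')\in\cT_a\times\cT_b$ with $a\ne b$ is {\em clustered} if
\[
\emptyset\ne S_T\cap S_{T'}\subseteq W\cap T^*\cap(T')^* .
\]
Let $Q=\sum(e_a1_T)(e_b1_{T'})$, summed over all $a\ne b$ and all clustered pairs. The {\em cluster
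coherence} is $\mu_c=\int Q$.
\end{definition}

\begin{lemma}\label{lemm:coherence}
We have $\mu_c\le C\lambda|F|$.
\end{lemma}

\pf For a clustered pair, $R=S_T\cap S_{T'}$ is nonempty and bounded. So $(\beta_a,\beta_b)$ are
linear coordinates, in which $R$ is a product $I\times I'$ of intervals. On $T$, the function $e_a$
is a function of $\beta_a\in I$ with mean at most $2\lambda$, and similarly for $e_b$ on $T'$.
Extending these two functions along the strips and using Fubini's theorem,
\[
\int(e_a1_T)(e_b1_{T'})\le4\lambda^2|R| .
\]
For fixed $a$, the sets $S_T\cap T^*$, $T\in\cT_a$, lie in $\Omega_a$. They overlap at most three
times, because $S_T\cap T^*\subseteq T+\{-1,0,1\}v_a$ and the tubes are disjoint. Hence
$\sum1_R\le9N^21_W$, and $\mu_c\le36\lambda^2\int_WN^2$. Now apply Proposition \ref{prop:W}. \qed

\subsection{Long Indices}

The next lemma is the heart of the argument. It shows that the clustered pairs carry a fixed
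proportion of all the pairs at a point where many long tubes meet.

\begin{lemma}\label{lemm:long}
If $\sum_{k>\kappa(x)+1}e_k^{\rm tube}(x)>r/4$, then $Q(x)\ge r^2/200$.
\end{lemma}

\pf Let $j=\kappa(x)+1$. Consider the indices $k>j$ for which $x$ lies in a tube $T_k\in\cT_k$, and
abbreviate $\nu_k=\nu_{T_k}$ and $e_k=e_k(x)$.

{\it Removing wide tubes.} Call $T_k$ wide if $|\nu_k|\le1$ on $P_j$. Since $|\alpha_k|\le\eps$ on
$P_j$, \eqref{eq:star} then gives $x+P_j\subseteq T_k^*$. But $x+P_j\not\subseteq W$, so at most
$r/100$ of the tubes are wide. Let $L$ be the set of remaining indices. Since $e_k\le1$,
\[
\Theta:=\sum_{k\in L}e_k\ge r/4-r/100>r/5\ge20 .
\]

{\it The remaining tubes cross.} We claim that for distinct $a,c\in L$,
\begin{equation}\label{eq:cross}
|\nu_a(y)|\le2\ \text{ and }\ |\nu_c(y)|\le2\quad\Longrightarrow\quad|\alpha_c(y)|<1 .
\end{equation}
Indeed, $\nu_c(P_j)\supseteq[-1,1]$ and $\ker\nu_c=\bR v_c$, and likewise for $a$. Hence
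$y=z+tv_c=z'+t'v_a$ with $z,z'\in2P_j$. By \eqref{eq:S2}, the vectors $v_a,v_c$ are linearly
independent and
\[
tv_c-t'v_a=z'-z\in4\eps\,\Pi(v_a,v_c).
\]
So $|t|\le4\eps$, and $|\alpha_c(y)|\le|\alpha_c(z)|+|t|\le6\eps$. This proves \eqref{eq:cross}.

For distinct $a,b\in L$, let $R_{ab}=S_{T_a}\cap S_{T_b}$. Each $y\in R_{ab}$ satisfies
$|\nu_a(y-x)|<1$ and $|\nu_b(y-x)|<1$. By \eqref{eq:cross} and \eqref{eq:star}, we have
$R_{ab}\subseteq T_a^*\cap T_b^*$.

{\it Comparing three tubes.} Say that $c\in L\setminus\{a,b\}$ {\em encloses} $(a,b)$ if
$\nu_c=s\nu_a+s'\nu_b$ with $|s|,|s'|\le1$. In this case $|\nu_c(y-x)|<2$ on $R_{ab}$, and
\eqref{eq:cross} and \eqref{eq:star} give $R_{ab}\subseteq T_c^*$.

Among any three indices in $L$, one encloses the other two. To see this, label them so that
$|\det(\nu_a,\nu_b)|$ is largest, and apply Cramer's rule. Let $\Theta_{ab}\le\Theta$ be the sum of
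$e_c$ over all $c$ enclosing $(a,b)$. Then, summing over ordered tuples in $L$,
\[
\sum_{a\ne b}e_ae_b\Theta_{ab}\ge\frac13\sum_{a,b,c\text{ distinct}}e_ae_be_c
\ge\frac13\Theta(\Theta-1)(\Theta-2)\ge\frac{\Theta^3}4 .
\]
The pairs with $\Theta_{ab}\le\Theta/8$ contribute at most $\Theta^3/8$ to the left side. Therefore
\[
\sum_{a\ne b,\ \Theta_{ab}>\Theta/8}e_ae_b\ge\frac{\Theta^2}8\ge\frac{r^2}{200}.
\]
Each pair in this sum is enclosed by more than $\Theta/8>r/100$ indices. Hence $N>r/100$ on $R_{ab}$,
and $(T_a,T_b)$ is clustered. The lemma is proved. \qed

\section{Boundedness of the Maximal Function}\label{sec:bounded}

We first derive an estimate for arbitrary separated systems and then apply it to polygons inscribed
in $\Gamma$.

\subsection{Abstract Estimate for Separated Systems}

\begin{proposition}\label{prop:tail}
Let $G=\sum_ke_k$. For each $\delta\in(0,1)$ and $r\ge100$,
\[
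|\{G>r\}|\le C_\delta\,r^{-3+\delta}|F| .
\]
Consequently, $\|G\|_q\le C_q|F|^{1/q}$ for $1\le q<3$.
\end{proposition}

\pf Suppose that $G(x)>r$ and that $x$ lies in none of the sets estimated in Lemmata
\ref{lemm:discard} and \ref{lemm:short}. Then $\sum_ke_k^{\rm tube}(x)>r/2$, and the short indices
contribute at most $r/4$. By Lemma \ref{lemm:long}, $Q(x)\ge r^2/200$. Such points form a set of
measure at most $200r^{-2}\mu_c\le C\lambda r^{-2}|F|$, by Lemma \ref{lemm:coherence}. Since
$\lambda r^{-2}=r^{-3+\delta}$, the first claim follows. For the second, choose $\delta<3-q$ and
integrate the distribution function, using $\int G=|F|$ on the set $\{G\le100\}$. \qed

\begin{theorem}\label{theo:segments}
For every separated system and every $p>3/2$,
\[
\big\|\max_k\sigma_k*|f|\big\|_p\le C_p\|f\|_p ,
\]
where $C_p$ depends only on $p$.
\end{theorem}

\pf Let $3/2<p<\infty$, $0\le f\in L^p$, and $s>0$. Partition $F=\{\max_k\sigma_k*f>s\}$, which has
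finite measure, into sets $F_k$ on which $\sigma_k*f>s$. Then
\[
s|F|\le\int f\sum_kg_k,\qquad g_k(x)=\frac12\int_{-1}^11_{F_k}(x+p_k+tv_k)\,dt .
\]
Let $e_k^{(i)}$ be the function $e_k$ for the shift $z_k=-p_k-iv_k$, where $i=-1,0,1$. A segment
$x+[-1,1]v_k$ meets only three consecutive cells, so $g_k\le\frac12\sum_ie_k^{(i)}$. The dual
exponent $q$ of $p$ is less than $3$. H\"older's inequality and Proposition \ref{prop:tail} thus give
$s|F|\le C\|f\|_p|F|^{1/q}$. This is weak type $(p,p)$ for every $p>3/2$, and Marcinkiewicz
interpolation with $L^\infty$ gives the claim. \qed

\subsection{Application to Convex Curves}

Assume \eqref{eq:doubling}. For $k\in\bZ$, let $I_k=[2^k,2^{k+1}]$, and let $\mu_k$ be the image under
$\Gamma$ of the uniform probability measure on $I_k$. For $n\ge1$, divide $I_k$ into $n$ equal
intervals. Let $\sigma_{k,i}^n$ be the uniform probability measure on the chord of $\Gamma$ over the
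$i$th interval, and set
\[
\mu_k^n=\frac1n\sum_{i=1}^n\sigma_{k,i}^n .
\]
The following two lemmata are proved in Section \ref{subsec:proofs2}.

\begin{lemma}\label{lemm:polygon}
For all $\xi\in\bR^2$ and $n\ge1$, we have $\sum_k|\hat\mu_k(\xi)-\hat\mu_k^n(\xi)|\le C_d/n$.
\end{lemma}

\begin{lemma}\label{lemm:separate}
For each $n$ there is an integer $1\le\Lambda\le C_d(1+\log n)$ with the following property. Fix $i$,
and take finitely many indices $k$ which are congruent modulo $\Lambda$ and satisfy $h(2^{k+1})>0$.
Then the measures $\sigma_{k,i}^n$, listed by increasing $k$, are those of a separated system.
\end{lemma}

\subsection{Proof of Theorem \ref{theo:main}}

We have $M_\gamma f\le2\sup_k\mu_k*|f|$. If $h(2^{k+1})=0$, then $\Gamma$ is a straight segment on
$[0,2^{k+1}]$. All such $k$ are controlled by the Hardy--Littlewood maximal function along one line.
By monotone convergence, it therefore suffices to bound $\max_k|\mu_k*f|$ uniformly, where $k$ ranges
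over a finite set of indices with $h(2^{k+1})>0$. By density and interpolation with $L^\infty$, we may
assume that $f$ is continuous with compact support and that $3/2<p<2$.

Fix $p_0\in(3/2,p)$. Splitting the indices into residue classes and averaging over $i$, Lemma
\ref{lemm:separate} and Theorem \ref{theo:segments} give
\begin{equation}\label{eq:polygonbound}
\big\|\max_k|\mu_k^n*f|\big\|_s\le C(1+\log n)\|f\|_s,\qquad s\in\{p_0,p\}.
\end{equation}
Thus the sublinear operator $D_nf=\max_k|(\mu_k^{2n}-\mu_k^n)*f|$ has norm $O(1+\log n)$ on
$L^{p_0}$. Bounding the maximum by an $\ell^2$ sum and using Plancherel's theorem, Lemma
\ref{lemm:polygon} shows that its norm on $L^2$ is $O(1/n)$. By interpolation, its norm on $L^p$ is
$O(n^{-\theta}(1+\log n))$ for some $\theta>0$.

Since $\mu_k^n*f\to\mu_k*f$ pointwise as $n\to\infty$,
\[
\max_k|\mu_k*f|\le\max_k|\mu_k^1*f|+\sum_{m=0}^\infty D_{2^m}f .
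\]
The first term is bounded by \eqref{eq:polygonbound}, and the series converges in $L^p$. \qed

\section{Sharpness of the Exponent}\label{sec:sharp}

The example is a continuous form of the integer grid, the classical extremal configuration for the
Szemer\'edi--Trotter theorem.

\subsection{A Periodic Test Function}

Let $\bT^2=\bR^2/\bZ^2$.

\begin{lemma}\label{lemm:grid}
There is $c>0$ such that, for each large integer $n$, there is a bounded function $g\ge0$ on $\bT^2$
with $\int g^{3/2}\le Cn^{-3}\log n$ and
\[
\int_0^1g(\tau,u+j\tau)\,d\tau\ge c\,n^{-2}\log n
\]
whenever $j\in\{1,\dots,n\}$ and $\operatorname{dist}(u,\bZ)\le1/n$.
\end{lemma}

\pf For integers $1\le b\le n/5$ and $0\le a,a'<b$ with $\gcd(a,b)=1$, let $g=b^{-2}$ on the box
\[
\Big[\frac ab,\frac ab+\frac1{n^2}\Big]\times\Big[\frac{a'}b-\frac2n,\frac{a'}b+\frac2n\Big]
\pmod{\bZ^2},
\]
and let $g=0$ elsewhere. The boxes are disjoint, since distinct fractions $a/b$ are more than $n^{-2}$
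apart modulo $1$ and $4/n<1/b$. Each $b$ contributes at most $b^2$ boxes of area $4n^{-3}$, so
$\int g^{3/2}\le4n^{-3}\sum_bb^{-1}$.

If $\tau\in[a/b,a/b+n^{-2}]$, then $u+j\tau$ is within $2/n$ of $ja/b$ modulo $1$, and hence
$g(\tau,u+j\tau)=b^{-2}$. With Euler's function $\varphi$, the line integral is therefore at least
$n^{-2}\sum_{b\le n/5}\varphi(b)b^{-2}\ge c\,n^{-2}\log n$. \qed

\subsection{Proof of Theorem \ref{theo:sharp}}

Let $\omega_k=1$ for $k\ge0$, and let $\omega_k=2^{-m^3}$ for $m^2\le-k<(m+1)^2$, $m\ge1$. Take
$0\le\psi\in C_c^\infty(1,3/2)$ with integral $1$, and define $\gamma$ by
\[
\gamma(0)=\gamma'(0)=0,\qquad\gamma''(t)=\sum_k\omega_k2^{-k}\psi(2^{-k}t).
\]
As $k\to-\infty$, $\omega_k$ decays faster than every power of $2^k$. So $\gamma$ is convex and smooth
on $[0,\infty)$. With $\Psi(u)=\int_0^u\tau\psi(\tau)\,d\tau$, we have
$h(t)=\sum_k\omega_k2^k\Psi(2^{-k}t)$. Since $\omega_k$ is nondecreasing, $h(2t)\ge2h(t)$.

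On $J_k=[3\cdot2^{k-1},2^{k+1}]$ the curve is straight, with slope $\sum_{i\le k}\omega_i$. Fix a large
$m$, and let $n=2m+1$ and $\omega=2^{-m^3}$. The $n$ indices $k_1<\dots<k_n$ with $m^2\le-k<(m+1)^2$
give slopes of the form $s+j\omega$, $j=1,\dots,n$. For large $m$ we also have $|\Gamma(t)|\le1/16$ on
$[0,2^{k_n+1}]$. Let
\[
Ax=L\,\big(x_1,(x_2-sx_1)/\omega\big),
\]
where $L$ is so large that $L|J_{k_1}|\ge1$ and the fundamental domains $A^{-1}(z+[0,1)^2)$,
$z\in\bZ^2$, have diameter at most $1/16$. With $g$ from Lemma \ref{lemm:grid}, set
$f=(g\circ A)1_{B(0,1/4)}$. Then
\[
\int f^{3/2}\le Cn^{-3}\log n .
\]

Let $x\in B(0,1/8)$ and $y=Ax$. As $t$ runs through $J_{k_j}$, the point $A(x-\Gamma(t))$ runs through
at least one full period of the line $\tau\mapsto(\tau,u+j\tau)$. Here $u=y_2-jy_1+c_j$, with $c_j$
independent of $x$. Full periods make up at least half of $J_{k_j}$, and $J_{k_j}$ is a quarter of
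$[0,2^{k_j+1}]$. Hence the mean of $f(x-\Gamma(t))$ over $[0,2^{k_j+1}]$ is at least
$(c/8)n^{-2}\log n$ whenever $y$, taken modulo $\bZ^2$, belongs to
\[
E_j=\{y\in\bT^2:\operatorname{dist}(y_2-jy_1+c_j,\bZ)\le1/n\}.
\]
The sets $E_j$ have measure $2/n$. They are pairwise independent, because
$y\mapsto(y_2-jy_1,y_2-j'y_1)$ preserves the measure on $\bT^2$ when $j\ne j'$. By the Cauchy--Schwarz
inequality, $|\bigcup_jE_j|\ge4/(2+4)=2/3$. The fundamental domains contained in $B(0,1/8)$ cover
$B(0,1/16)$. So the maximal function is at least $(c/8)n^{-2}\log n$ on a set of measure at least
$\frac23|B(0,1/16)|$.

Weak type $(3/2,3/2)$ would now imply $(\log n)^{3/2}\le C\log n$ for arbitrarily large $n$, which is
false. Weak type $(p,p)$ for some $p<3/2$ would imply strong type $(3/2,3/2)$ by interpolation with
$L^\infty$, so it fails as well. \qed

\subsection{Proof of Corollary \ref{coro:diff}}

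For $p>3/2$, convergence follows in the usual way from Theorem \ref{theo:main}, localization, and
the density of continuous functions.

For the converse we use Stein's theorem \cite{Ste61}: if $1\le p\le2$, and $T_j$ are bounded
translation invariant operators on $L^p(\bT^2)$ such that $T_jf$ converges almost everywhere for every
$f\in L^p(\bT^2)$, then $\sup_j|T_jf|$ is of weak type $(p,p)$. The test functions above are supported
in $B(0,1/4)$, so they disprove weak type $(3/2,3/2)$ on $\bT^2$ as well. Hence, for the curve of
Theorem \ref{theo:sharp}, convergence fails on a set of positive measure for some periodic function in
$L^{3/2}_{\rm loc}$. This function lies in $L^p_{\rm loc}$ for all $p\le3/2$. \qed

\section{Proofs}

\subsection{Proofs of Results from Section \ref{sec:tubes}}\label{subsec:proofs1}

\subsubsection{Proof of Lemma \ref{lemm:coarse}}

We use induction on $m$, for all $A$ simultaneously. We have $u_{k,A}\le A^2$ and
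$\int u_{k,A}=A^2|F_k|$, which settles $m=1$. For $m\ge2$, let $V_k=\sum_{a>k}u_{a,A}$. By telescoping,
\[
U_A^m\le m\sum_ku_{k,A}(u_{k,A}+V_k)^{m-1}\le C_{A,m}\sum_ku_{k,A}(1+V_k^{m-1}).
\]
By Fubini's theorem,
\[
\int u_{k,A}V_k^{m-1}=\frac1{|P_k|}\int_{F_k}\int_{y+z_k+AP_k}V_k(x)^{m-1}\,dx\,dy .
\]
In the inner integral, \eqref{eq:S1} gives $x-y\in AP_a$ for every $a>k$. Therefore
$u_{a,A}(x)\le u_{a,2A}(y)$, and $V_k(x)\le U_{2A}(y)$. Since the sets $F_k$ are disjoint,
\[
\int U_A^m\le C_{A,m}\Big(|F|+\int U_{2A}^{m-1}\Big),
\]
which completes the induction. \qed

\subsubsection{Proof of Lemma \ref{lemm:elongated}}

Take $E=2\sum_k(\rho_k-\chi_k)*u_k$. By Plancherel's theorem and the Cauchy--Schwarz inequality, it
suffices to bound $\sum_k|\hat\rho_k(\xi)-\hat\chi_k(\xi)|^2$ uniformly in $\xi$. Since $\chi_k$ is the
convolution of $\rho_k$ with the uniform probability measure on $[-1,1]w_k$,
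\[
|\hat\rho_k(\xi)-\hat\chi_k(\xi)|\le2\min(1,|v_k\cdot\xi|^{-1})\min(1,|w_k\cdot\xi|).
\]
Let $n_k=\max_{y\in P_k}|y\cdot\xi|=|v_k\cdot\xi|+|w_k\cdot\xi|$. Then $n_{k+1}\ge100n_k$, so the terms
with $n_k\le1$ are dominated by a geometric series.

Let $k_0$ be the first index with $n_{k_0}>1$, if there is one. If $j\ge1$ and $k_0+j\le a<b$, then
\eqref{eq:S2} gives
\[
|v_a\cdot\xi|+|v_b\cdot\xi|\ge100\,n_{k_0+j-1}>100^j .
\]
Hence at most $j+1$ indices $a\ge k_0$ satisfy $|v_a\cdot\xi|\le100^j/2$. It follows that
\[
\sum_{a\ge k_0}\min(1,|v_a\cdot\xi|^{-2})\le2+4\sum_{j\ge1}(j+2)100^{-2j},
\]
and the lemma is proved. \qed

\subsection{Proofs of Results from Section \ref{sec:bounded}}\label{subsec:proofs2}

For $0<t<t'$, the monotonicity of $\gamma'$ gives
\begin{equation}\label{eq:slopes}
\frac{h(t')-h(t)}{t'}\le\gamma'(t')-\gamma'(t)\le\frac{h(t')-h(t)}t .
\end{equation}
Combining this with \eqref{eq:doubling},
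\begin{equation}\label{eq:turn}
\gamma'(2^dt)-\gamma'(t)\ge\frac{h(2^dt)}{2^{d+1}t}\ge\frac{h(t)}{2^dt}.
\end{equation}

\subsubsection{Proof of Lemma \ref{lemm:polygon}}

If $\xi_2=0$, every term vanishes. Otherwise let $s=-\xi_1/\xi_2$ and $\Phi(t)=\xi\cdot\Gamma(t)$, so
that $\Phi'=\xi_2(\gamma'-s)$ is monotone. Let $J$ be one of the intervals of length $\ell=2^k/n$ in
$I_k$, and let $\Phi_0$ be the affine function which agrees with $\Phi$ at the endpoints of $J$. Let
$Y_J$ be the smallest closed interval containing the values of $\ell\Phi'$ on the interior of $J$. It
also contains $\ell\Phi_0'$. We claim that
\begin{equation}\label{eq:chord}
\Big|\frac1\ell\int_J(e^{-i\Phi}-e^{-i\Phi_0})\,dt\Big|\le C\int_{Y_J}\frac{dy}{1+y^2}.
\end{equation}
If $Y_J$ meets $[-1,1]$, the left side is at most $\min(2,|Y_J|)$, and the integral on the right is
at least $\min(1,|Y_J|)/5$. If not, the agreement at the endpoints gives
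\[
\int_J(e^{-i\Phi}-e^{-i\Phi_0})\,dt=\int_J\Big(\frac1{\Phi'}-\frac1{\Phi_0'}\Big)\Phi'e^{-i\Phi}\,dt .
\]
The bracket is monotone, and both its size and its variation are at most
$\ell\int_{Y_J}y^{-2}\,dy$. Integration by parts proves \eqref{eq:chord}.

The intervals $Y_J$, $J\subseteq I_k$, have disjoint interiors. If $Y_k$ is their convex hull, then
\[
|\hat\mu_k(\xi)-\hat\mu_k^n(\xi)|\le\frac Cn\int_{Y_k}\frac{dy}{1+y^2}.
\]
Let $a_k=|\xi_2|h(2^k)/n$. By \eqref{eq:slopes}, $|Y_k|\le a_{k+1}$. Let
$t_*=\sup\{t>0:\gamma'(t)<s\}$, with $\sup\emptyset=0$. If $2^{k+1+d}<t_*$, apply \eqref{eq:turn} with
$t=2^{k+1}$. If $2^{k-d}>t_*$, apply it with $t=2^{k-d}$. In both cases
$\operatorname{dist}(0,Y_k)\ge2^{-d-1}a_k$. Hence, for all but at most $2d+2$ values of $k$,
\[
\int_{Y_k}\frac{dy}{1+y^2}\le C_d\min(1,a_{k+1},a_k^{-1}),
\]
and for the exceptional values the integral is at most $\pi$. Since $a_k$ is nondecreasing and
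$a_{k+d}\ge2a_k$, the sum over $k$ is at most $C_d$. \qed

\subsubsection{Proof of Lemma \ref{lemm:separate}}

Let $p_k$ be the midpoint and $s_k\in[\gamma'(2^k),\gamma'(2^{k+1})]$ the slope of the chord. Set
\[
\ell_k=2^k/n,\qquad\eta_k=h(2^{k+1}),\qquad v_k=\tfrac12\ell_k(1,s_k),\qquad w_k=(0,\eta_k).
\]
Then $P_k=\{y:|y_1|\le\ell_k/2,\ |y_2-s_ky_1|\le\eta_k\}$. By \eqref{eq:slopes}, for every $j\in\bZ$,
\[
\gamma'(2^{j+1})-\gamma'(2^j)\le2^{-j}\eta_j .
\]
For $t\in I_k$, the identity $\gamma(t)-s_kt=t(\gamma'(t)-s_k)-h(t)$ thus gives
$|\gamma(t)-s_kt|\le3\eta_k$. So each $y\in p_k+P_k$ satisfies $|y_1|\le2^{k+1}$ and
$|y_2-s_ky_1|\le4\eta_k$.

Let $a>k$. By \eqref{eq:doubling}, $\eta_j\le2\cdot2^{-(a-j)/d}\eta_a$ for $j\le a$. Hence, for such $y$,
\[
|y_2-s_ay_1|\le4\eta_k+2^{k+1}\sum_{j=k}^a2^{-j}\eta_j\le\big(12+4(a-k)\big)2^{-(a-k)/d}\eta_a .
\]
Also $|y_1|\le4n2^{-(a-k)}\ell_a/2$. We conclude that
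\begin{equation}\label{eq:nest}
p_k+P_k\subseteq C_d\,n\,2^{-(a-k)/(2d)}P_a .
\end{equation}

Now let $b\ge a+d+1$. By \eqref{eq:turn}, $s_b-s_a\ge2^{-a-1-d}\eta_a$. Write $y\in P_a$ as
$y=\alpha v_a+\beta v_b$. Since $y_2-s_ay_1=\beta\ell_b(s_b-s_a)/2$, we obtain
$|\beta|\ell_b\le2^{d+2}n\ell_a$. Since $2y_1=\alpha\ell_a+\beta\ell_b$, it follows that
$|\alpha|\le1+2^{d+2}n$. Thus
\begin{equation}\label{eq:span}
P_a\subseteq2^{d+3}n\,\Pi(v_a,v_b).
\end{equation}
Let $\Lambda$ be the least integer such that $\Lambda\ge d+1$ and
$2^{d+3}C_d\,n^22^{-\Lambda/(2d)}\le\eps$, with $C_d$ from \eqref{eq:nest}. Then
$\Lambda=O_d(1+\log n)$. For indices in one residue class modulo $\Lambda$, \eqref{eq:nest} gives
\eqref{eq:S1}. It also holds with $P_k$ in place of $p_k+P_k$, by symmetry and convexity, and together
with \eqref{eq:span} this gives \eqref{eq:S2}. \qed

\begin{thebibliography}{99}

\bibitem{CCVWW89} A. Carbery, M. Christ, J. Vance, S. Wainger, and D. Watson, {\it Operators associated
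to flat plane curves: $L^p$ estimates via dilation methods}, Duke Math. J. {\bf 59} (1989), 675--700.

\bibitem{CZ94} A. Carbery and S. Ziesler, {\it Hilbert transforms and maximal functions along rough flat
curves}, Rev. Mat. Iberoamericana {\bf 10} (1994), 379--393.

\bibitem{CCC86} H. Carlsson, M. Christ, A. C\'ordoba, J. Duoandikoetxea, J. L. Rubio de Francia, J. Vance,
S. Wainger, and D. Weinberg, {\it $L^p$ estimates for maximal functions and Hilbert transforms along flat
convex curves in $\bR^2$}, Bull. Amer. Math. Soc. {\bf 14} (1986), 263--267.

\bibitem{Chr91} M. Christ, {\it Examples of singular maximal functions unbounded on $L^p$}, Publ. Mat.
{\bf 35} (1991), 269--279.

\bibitem{Cor77} A. C\'ordoba, {\it The Kakeya maximal function and the spherical summation multipliers},
Amer. J. Math. {\bf 99} (1977), 1--22.

\bibitem{CF75} A. C\'ordoba and R. Fefferman, {\it A geometric proof of the strong maximal theorem},
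Ann. of Math. {\bf 102} (1975), 95--100.

\bibitem{DK13} D. L. Donoho and G. Kutyniok, {\it Microlocal analysis of the geometric separation
problem}, Comm. Pure Appl. Math. {\bf 66} (2013), 1--47.

\bibitem{GSW19} L. Guth, N. Solomon, and H. Wang, {\it Incidence estimates for well spaced tubes},
Geom. Funct. Anal. {\bf 29} (2019), 1844--1863.

\bibitem{HH26} Y. Han and B. Hu, {\it Hardy space estimates for the parabolic maximal operator below
$p=1$}, arXiv:2607.15427.

\bibitem{Kut14} G. Kutyniok, {\it Geometric separation by single-pass alternating thresholding},
Appl. Comput. Harmon. Anal. {\bf 36} (2014), 23--50; arXiv:1204.6120.

\bibitem{NVWW83} A. Nagel, J. Vance, S. Wainger, and D. Weinberg, {\it Hilbert transforms for convex
curves}, Duke Math. J. {\bf 50} (1983), 735--744.

\bibitem{NVWW85} A. Nagel, J. Vance, S. Wainger, and D. Weinberg, {\it Maximal functions for convex
curves}, Duke Math. J. {\bf 52} (1985), 715--722.

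\bibitem{STW04} A. Seeger, T. Tao, and J. Wright, {\it Singular maximal functions and Radon transforms
near $L^1$}, Amer. J. Math. {\bf 126} (2004), 607--647.

\bibitem{SW11} A. Seeger and J. Wright, {\it Problems on averages and lacunary maximal functions},
Banach Center Publ. {\bf 95} (2011), 235--250.

\bibitem{Ste61} E. M. Stein, {\it On limits of sequences of operators}, Ann. of Math. {\bf 74} (1961),
140--170.

\bibitem{SW78} E. M. Stein and S. Wainger, {\it Problems in harmonic analysis related to curvature},
Bull. Amer. Math. Soc. {\bf 84} (1978), 1239--1295.

\bibitem{ST83} E. Szemer\'edi and W. T. Trotter, {\it Extremal problems in discrete geometry},
Combinatorica {\bf 3} (1983), 381--392.

\bibitem{Zie94} S. Ziesler, {\it $L^p$-boundedness of the Hilbert transform and maximal function
associated to flat plane curves}, Proc. Amer. Math. Soc. {\bf 122} (1994), 1035--1043.

\end{thebibliography}

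\end{document}
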